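\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\HH}{\mathcal{H}^{d-1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bT}{\mathbf{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

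\title{Two-term semiclassical spectral asymptotics and the optimal remainder for Schr\"odinger operators with piecewise Lipschitz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the eigenvalue counting function of a semiclassical Schr\"odinger operator in $L^2(\R^d)$, $d\geq3$, at order $\hbar^{1-d}$. The potential is only Lipschitz and may jump across a rectifiable interface, so there is no classical flow. We prove that the coefficient of $\hbar^{1-d}$ is an explicit surface term, up to an oscillation which is optimally bounded by the modulus of the family of closed generalised orbits. This gives a two-term Weyl law when the closed orbits are negligible. It also gives the best constant in the sharp Weyl law for Lipschitz potentials, and this constant is attained by the harmonic oscillator.
\end{abstract}

\section{Introduction}

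Let $H_\hbar=-\hbar^2\Delta+V$ act in $L^2(\R^d)$ and let $N(\hbar)=\Tr[\one_{(-\infty,0]}(H_\hbar)]$. The Weyl law is the formula
\begin{equation}\label{weyl}
N(\hbar)=W\hbar^{-d}+o(\hbar^{-d}),\qquad W=\frac1{(2\pi)^d}\int_{\R^{2d}}\one_{(-\infty,0]}(p^2+V(x))\,dxdp .
\end{equation}
For $d\geq3$ it requires no regularity of $V$, see Frank \cite{Frank}.

For smooth potentials the next order is well understood. Helffer and Robert \cite{HR} proved that the error is $\cO(\hbar^{1-d})$. It is $o(\hbar^{1-d})$ if the periodic orbits of energy zero form a null set. This was shown by Petkov and Robert \cite{PR}, following Duistermaat and Guillemin \cite{DG} and Ivrii \cite{Iv80}. In general the periodic orbits produce an oscillating term of order $\hbar^{1-d}$, described by Safarov \cite{Saf89} and by Petkov and Popov \cite{PP}.

Much less is known without smoothness. The work of Zielinski \cite{Zie}, Bronstein and Ivrii \cite{BI} and Ivrii \cite{Iv03} gives errors of the sharp order when the first derivatives of the coefficients have a suitable modulus of continuity. Mikkelsen \cite{Mik} proved the bound $\cO(\hbar^{1-d})$ in $\R^d$, $d\geq3$, for potentials of class $C^{1,1/2}$ near the allowed region, without a non-critical condition. For Lipschitz potentials his method gives $\cO(\hbar^{2/3-d})$, and he conjectured that the sharp order holds.

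We prove this conjecture, but our aim is to go beyond the order of the error. How large can the term of order $\hbar^{1-d}$ be? Is it still governed by periodic orbits when Newton's equation has no uniqueness, or when rays split at a rough discontinuity?

\subsection{Main results}

\begin{assumption}\label{A}
Let $d\geq3$ and let $V\in L^1_{loc}(\R^d)$ be real. There are $\nu>0$, a bounded open set $\Omega$ and a compact, possibly empty, set $J\subset\Omega$ with the following properties.
\begin{enumerate}[label=$\roman*)$,nosep]
\item $V\geq\nu$ outside a compact subset of $\Omega$.
\item $J$ is countably $(d-1)$-rectifiable, and $C^{-1}r^{d-1}\leq\HH(J\cap B(y,r))\leq Cr^{d-1}$ for $y\in J$ and $r\leq1$.
\item On $\Omega\setminus J$ the potential is locally Lipschitz, and $V$ and $\nabla V$ are bounded.
\item $|V|\geq\nu$ in a neighbourhood of $J$.
\end{enumerate}
\end{assumption}

For instance, $J$ may be any finite union of compact Lipschitz hypersurfaces, which may cross or touch. Condition $iv)$ says that the interface stays away from the zeros of $V$. No non-critical condition is imposed at these zeros.

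At $\HH$-almost every $y\in J$ the blow-ups of $\HH|_J$ converge to the measure on a hyperplane $n(y)^\perp$, see \cite[Theorem 2.83]{AFP}. We call such points \emph{regular}. By $ii)$ the set $J$ lies, near a regular point, in arbitrarily thin cones around this hyperplane. Hence $V$ has non-tangential limits $V^\pm(y)$ from the sides $\pm n(y)$, and we orient the unit vector $n$ so that $V^-\leq V^+$. The surface term is
\begin{equation}\label{S}
S=\frac1{(2\pi)^{d-1}}\int_J\int_{\R^{d-1}}\xi_y(-q^2)\,dq\,d\HH(y),
\end{equation}
where
\[
\xi_y(E)=\Big(\frac1\pi\arcsin\sqrt{\frac{E-V^-(y)}{V^+(y)-V^-(y)}}-\frac14\Big)\one_{(V^-(y),V^+(y))}(E).
\]

Let $\Sigma=\{(x,p)\,|\,p^2+V(x)=0,\ p\neq0,\ x\notin J\}$. Its Liouville measure is $d\mu_\Sigma=\frac12V_-(x)^{d/2-1}dx\,d\omega$, where $\omega=p/|p|$ and $V_-=\max(0,-V)$. We fix bounded Borel representatives of $\nabla V$ on $\Omega\setminus J$ and of $n$ on $J$.

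\begin{definition}\label{orbit}
An \emph{orbit} is a curve $(x(s),p(s))$, with $x$ Lipschitz and $p$ of bounded variation, which lies in $\Sigma$ for almost every $s$ and satisfies
\[
dx=2p\,ds,\qquad dp=-\nabla V(x)\,ds+n(x)\,d\lambda
\]
for some finite signed measure $\lambda$ carried by $\{s\,|\,x(s)\in J\}$. It is \emph{closed} if $s$ runs over a circle of positive length. A property holds for \emph{almost every} closed orbit if there is a $\mu_\Sigma$-integrable Borel function $g:\Sigma\to[0,\infty]$ such that $\oint g\,ds=\infty$ on every closed orbit where the property fails.
\end{definition}

At a smooth interface these are the laws of reflection and refraction. We assume neither that orbits are unique nor that they meet $J$ finitely often.

\begin{definition}
A \emph{weight} is a function $\beta(x,p)=|p|^{-1}\beta_0(x,p/|p|)$, where $\beta_0\geq0$ is bounded, Borel, and continuous in the second variable uniformly in $x$. The \emph{modulus of the closed orbits} is
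\[
\mathcal M=\inf\Big\{\int_\Sigma\beta\,d\mu_\Sigma\ \Big|\ \beta\text{ is a weight and }\oint\beta\,ds\geq1\text{ for almost every closed orbit}\Big\}.
\]
\end{definition}

This is Fuglede's $1$-modulus \cite{Fug}, with a restricted class of weights. Our main theorem makes no assumption on the dynamics.

\begin{thm}\label{main}
Suppose that $V$ satisfies Assumption~\ref{A}. Then $N(\hbar)=W\hbar^{-d}+\cO(\hbar^{1-d})$, and
\begin{equation}\label{mainineq}
\limsup_{\hbar\to0}\ \hbar^{d-1}\big|N(\hbar)-W\hbar^{-d}-S\hbar^{1-d}\big|\leq\frac{\mathcal M}{2(2\pi)^{d-1}}.
\end{equation}
\end{thm}

The first consequence is the sharp Weyl law with its best constant.

\begin{thm}\label{best}
Suppose that $V$ satisfies Assumption~\ref{A} with $J=\emptyset$. Then
\begin{equation}\label{bestineq}
\limsup_{\hbar\to0}\ \hbar^{d-1}\big|N(\hbar)-W\hbar^{-d}\big|\leq\frac{|\mathbb S^{d-2}|\,|\mathbb S^{d}|}{4(2\pi)^d\,|\mathbb S^{d-1}|}\int_{\{V<0\}}|V|^{\frac{d-3}2}|\nabla V|\,dx .
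\end{equation}
For $V=x^2-1$ there is equality in both \eqref{mainineq} and \eqref{bestineq}.
\end{thm}

For $d=3$ the right-hand side is $\frac1{32\pi}\int|\nabla V_-|\,dx$. The second consequence is a two-term Weyl law.

\begin{thm}\label{two}
Suppose that $V$ satisfies Assumption~\ref{A} and that the points of $\Sigma$ which lie on closed orbits form a $\mu_\Sigma$-null set. Then
\begin{equation}\label{twoterm}
N(\hbar)=W\hbar^{-d}+S\hbar^{1-d}+o(\hbar^{1-d}).
\end{equation}
In particular, \eqref{twoterm} holds whenever $V$ is a non-zero constant on each of finitely many bounded polyhedra and a positive constant elsewhere.
\end{thm}

The result closest to Theorem~\ref{two} is Safarov's two-term formula for transmission problems with smooth coefficients and interfaces \cite{Saf87}. The theory of branching billiards usually also assumes that trajectories with infinitely many reflections in finite time are negligible, see \cite{JSS}. No separate assumption of this kind is needed here. Surface terms for potential steps were computed in the physics literature \cite{Prange}. For Lipschitz boundaries, Frank and Larson \cite{FL} proved two-term asymptotics for sums of Dirichlet eigenvalues, where periodic orbits play no role. For smooth potentials a bound like \eqref{mainineq} can be read off from the oscillating term in \cite{Saf89,PP}. We have not found \eqref{bestineq} in the literature even in that case. We do not treat $d\leq2$, or interfaces which meet the zeros of $V$.

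\subsection{Organisation of the paper}

We do not regularise the potential. Section~\ref{pre} fixes notation and recalls three classical tools.

In Section~\ref{aux} we add a small absorbing potential and cut momentum space into pieces, on each of which the particle drifts in one direction. The pieces are joined by a rotation of two copies of the operator, as in Whitehead's lemma from $K$-theory. The error made in joining them is essentially a derivative in the spectral parameter. This avoids the logarithmic loss which comes from summing over dyadic scales.

In Section~\ref{proof} we localise the traces, relate the remaining oscillation to closed orbits and prove the main theorems. The propagation of semiclassical measures along rough or non-unique orbits has been studied before, in particular in \cite{AFGP,BDL}. The multiscale argument near the zeros of $V$ is due to Ivrii \cite{Iv100}, and we use it in the form of \cite{Sob,Mik}.

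\section{Preliminaries}\label{pre}

We write $\norm\cdot$, $\norm\cdot_1$ and $\norm\cdot_2$ for the operator, trace and Hilbert--Schmidt norms. We put $D=-i\nabla$, $\jp x=(1+x^2)^{1/2}$ and $g_0=\one_{(-\infty,0]}$. For almost analytic extensions, the Helffer--Sj\"ostrand formula and semiclassical measures we refer to \cite{Zw,Ger}.

\subsection{Microscopic units and weights}

We mostly work after the dilation which turns $H_\hbar$ into $D^2+V(\hbar x)$. A macroscopic cut-off $\chi\in C_0^\infty(\R^d)$ then acts as multiplication by $\chi(\hbar x)$. Let $Q_y$ be the unit cube centred at $y$, let $\one_y$ be its characteristic function, and put $\Tr_\chi X=\sum_{y\in\mathbb Z^d}\Tr[\one_y\chi X\one_y]$.

An operator $X$ is \emph{short} if $\norm{\one_xX\one_y}\leq C_N\jp{x-y}^{-N}$ for all $N$. For $b\in C_0^\infty(\R^d)$ the operator $b(D)$ satisfies this estimate in trace norm.

With $k=d+5$ and $0<\hbar\leq1$ we define
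\[
a(x)=\int_{J/\hbar}\jp{x-y}^{-k}\,d\HH(y),\qquad A(x)=a(x)+\hbar\jp{\hbar x}^{-k}.
\]
Then $A(x)\leq C\jp{x-y}^kA(y)$ and $\int A\leq C\hbar^{1-d}$. Assumption~\ref{A}~$ii)$ gives
\begin{equation}\label{abound}
c\jp{\dist(x,J/\hbar)}^{-k}\leq a(x)\leq C\jp{\dist(x,J/\hbar)}^{-6}.
\end{equation}
We say that $X$ is \emph{of size $A$} if $\norm{\one_xX\one_y}_1\leq C_NA(y)\jp{x-y}^{-N}$ for all $N$. In that case $A^{-1/2}XA^{-1/2}$ is bounded and $\norm X_1\leq C\hbar^{1-d}$. For bounded $r$ we have
\begin{equation}\label{dom}
\hbar^{d-1}\int rA\,dx=\int_J\int r\big(\tfrac y\hbar+x\big)\jp x^{-k}\,dx\,d\HH(y)+\int r\big(\tfrac y\hbar\big)\jp y^{-k}\,dy .
\end{equation}
We shall apply dominated convergence to the right-hand side. At a regular point $y$, with $x_n=x\cdot n(y)$, we have $V(y+\hbar x)\to V^\pm(y)$ for $\pm x_n>0$, and
\[
a(y/\hbar+x)\to a_0(x_n)=\int_{\R^{d-1}}\jp{(x',x_n)}^{-k}dx'=c_d\jp{x_n}^{-6}.
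\]

\subsection{Three classical tools}

Suppose that $F$ is holomorphic for $|\tau|<\tau_0$, $\im\tau>0$, and is bounded by a power of $1/\im\tau$. By Stokes' formula it has a distributional boundary value. If $\varphi\in C_0^\infty(-\tau_0,\tau_0)$ has an almost analytic extension $\tilde\varphi$ supported in the disc, then
\begin{equation}\label{bv}
\int F(\tau+i0)\varphi(\tau)\,d\tau=2i\int_{\im\tau>0}F\,\bar\partial\tilde\varphi\,L(d\tau),
\end{equation}
where $L$ is Lebesgue measure. The next lemma is a one-sided form of Bohr's inequality.

\begin{lemma}\label{beurling}
Let $\omega$ be a non-decreasing function on $\R$ with $\omega(t)=ct+\Theta(t)+r(t)$ almost everywhere. Suppose that $r$ is bounded, that $\Theta$ is polynomially bounded and that $\hat\Theta=0$ on $(-1,1)$. Then $|\omega(0)|\leq\pi c+C\norm r_\infty$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Convolve with a positive Schwartz function whose Fourier transform is supported in $(-1,1)$. This shows that $\omega$ has bounded increments on unit intervals, and then that $\Theta$ is bounded. Beurling's function \cite{Vaaler} provides $\Phi\geq g_0$ of exponential type $1$ with $\int(\Phi-g_0)=\pi$ and $\Phi'\in L^1$. The function $\Phi'$ is an $L^1$-limit of Schwartz functions with spectrum in $(-1,1)$, so $\int\Phi'\Theta=0$. Hence
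\[
0\leq\int(\Phi-g_0)\,d\omega=\pi c-\omega(0+)-\int\Phi'r\,dt .
\]
The lower bound follows by considering $-\omega(-t)$.
\end{proof}

For a vector measure $\bT$ on $\R^N$ let $\partial\bT(\alpha)=\int\nabla\alpha\cdot d\bT$. For an oriented rectifiable arc $\ell$ let $\bT_\ell$ be its unit tangent times arclength.

\begin{thm}[Smirnov {\cite[Theorem C]{Smi}}]\label{smirnov}
Suppose that $\bT$ has compact support and that $\partial\bT$ is a measure. Then there are a vector measure $\mathbf C$ with $\partial\mathbf C=0$ and a positive measure $\Pi$ on simple rectifiable arcs such that
\[
\bT=\mathbf C+\int\bT_\ell\,d\Pi,\qquad|\bT|=|\mathbf C|+\int|\bT_\ell|\,d\Pi,\qquad|\partial\bT|=\int|\partial\bT_\ell|\,d\Pi .
\]
\end{thm}

Thus $\mathbf C$ and almost every arc point in the direction of $\bT$. Moreover, almost every arc starts in the support of the negative part of $\partial\bT$.

\section{Auxiliary results and model problem}\label{aux}

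In the model problem the potential is bounded away from zero, and it may be complex.

\begin{assumption}\label{M}
Let $J$ be as above and let $0\leq\chi\in C_0^\infty(\R^d)$. The function $V$ is bounded, constant outside a ball, and locally Lipschitz on $\R^d\setminus J$ with bounded gradient. It is real near $J\cup\supp\chi$, and it satisfies $\im V\leq0$ and $|V|\geq2c_0>0$ everywhere. Moreover
\begin{equation}\label{beta}
\beta(x,p)=\gamma(x)+\zeta(x)^2\sum_j\gamma_j(x)\phi_j(p)^2 .
\end{equation}
Here the sum is finite, $\zeta,\phi_j\in C_0^\infty$ are real, $\gamma,\gamma_j$ are bounded real Borel functions, and $\gamma$ is constant outside a ball.
\end{assumption}

We introduce a real parameter $t$ and complex parameters $\tau$ and $z$, with $\im\tau>0$, $\im z\geq0$ and $|\tau|,|z|,\hbar|t|\leq\tau_0$. Put $\eta=\im z+\hbar$ and
\begin{equation}\label{U}
U=V(\hbar x)-\tau(a+\hbar)-t\hbar\gamma(\hbar x)-z,\qquad
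\cB=t\hbar\sum_j\zeta(\hbar x)\phi_j(D)\gamma_j(\hbar x)\phi_j(D)\zeta(\hbar x).
\end{equation}
We take $\tau_0$ so small that $c_0\leq|U|\leq C_0$, also for $|z|\leq2\tau_0$. The operator $\cB$ is self-adjoint and of size $A$.

From now on the constants $C$ and $1/c$ may grow like a power of $(1+|t|)/\im\tau$. Apart from this they depend only on bounds for the data in Assumption~\ref{M}. We have
\begin{equation}\label{Ubounds}
\im U\leq-c(A+\eta),\qquad|U(x)-U(y)|\leq C\jp{x-y}^{k+1}A(y).
\end{equation}
For the second estimate, use \eqref{abound} if the segment from $x$ to $y$ meets $J/\hbar$, and the gradient bound if it does not. It implies that $[U,b(D)]$ is of size $A$ for $b\in C_0^\infty$.

For a smooth symbol $P(p)$ with $\im P\leq0$ we write $G_P=(P(D)+U)^{-1}$, and we put $G=(D^2+U-\cB)^{-1}$. If $\cR$ is the inverse of an operator whose imaginary part is at most $-c(A+\eta)$, then for every bounded $X$
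\begin{equation}\label{diss}
\norm{(A+\eta)^{\frac12}\cR X}^2+\norm{X^*\cR(A+\eta)^{\frac12}}^2\leq C\norm{X^*\cR X},\qquad
\norm{(A+\eta)^{\frac12}\cR(A+\eta)^{\frac12}}\leq C .
\end{equation}
This follows by taking imaginary parts. When the symbol grows like $p^2$, the real part gives in addition $\norm{D\cR v}^2\leq C\norm{\cR v}^2+|\langle v,\cR v\rangle|$.

\subsection{Operators with a drift}

\begin{definition}
Let $P$ be smooth with $\im P\leq0$, and let $Z_P=\{\im P=0\}$. We call $P$
\begin{itemize}[nosep]
\item \emph{admissible} if $P-p^2$ or $P+i$ is in $C_0^\infty$, and $P=p^2$ and $\nabla P=2p$ on $Z_P$;
\item a \emph{drift} in the direction $e$ if it is admissible, $P+i\in C_0^\infty$ and $Z_P\subset\{p\cdot e>0\}$;
\item \emph{small} if $P\in C_0^\infty$ and $|P|\leq c_0/2$;
\item \emph{elliptic} if $P-p^2\in C_0^\infty$ and $\im P<0$ wherever $\re P\leq C_0+1$.
\end{itemize}
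Symbols of the last three kinds are called \emph{simple}.
\end{definition}

If $P$ is admissible and $\theta\in C_0^\infty(\R^d;[0,1])$, then $P^\theta=\theta P-i(1-\theta)$ is admissible and $Z_{P^\theta}\subset Z_P\cap\supp\theta$. Hence an admissible symbol agrees with a simple one near every point, including infinity. Near $p\neq0$, and near $0$ if $0\notin Z_P$, use $P^\theta$. Near $0\in Z_P$ use $\theta P$. Near infinity use $-i$ or an elliptic symbol.

\begin{lemma}\label{drift}
Let $P$ be simple, and let $U$ be any measurable function with $c_0\leq|U|\leq C_0$ and $\sup\im U<0$. If $P$ is small or elliptic, then $G_P$ is short. If $P$ is a drift in the direction $e$, there is a cone $\Gamma=\{x\,|\,x\cdot e\geq c|x|\}$ such that
\begin{equation}\label{cone}
\norm{\one_xG_P\one_y}\leq C_N\jp{x-y}^{-N}\quad\text{for }x-y\notin\Gamma,\qquad\norm{\one_XG_P\one_X}\leq CR
\end{equation}
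for every slab $X$ of width $R\geq1$ orthogonal to $e$. The constants depend only on $P$, $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
For small $P$ we have $\norm{G_P}\leq2/c_0$. For elliptic $P$ and small $\epsilon>0$ we have $\re[(\epsilon+i)(P(D)+U)]\geq c\jp D^2$. In both cases all iterated commutators of $G_P$ with $x$ are bounded, because $U$ commutes with $x$. So $G_P$ is short. In the elliptic case $DG_P$ is short as well.

Let $P$ be a drift. Choose a closed ball $\mathcal V\subset\{v\cdot e>0\}$ which contains $2Z_P$ in its interior, and let $h$ be its support function. Cut off the convolution kernel of $P(D)+i$ smoothly at distance $\varrho$. This gives an entire symbol $P_\varrho$ with $\norm{P-P_\varrho}_{C^1}\leq C_N\varrho^{-N}$, whose second derivatives are bounded for $|\im p|\leq1/\varrho$. There is $\epsilon>0$ such that, for unit vectors $\omega$ and large $\varrho$,
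\[
\im P_\varrho(p+i\omega/\varrho)\leq\im P+\varrho^{-1}\omega\cdot\nabla\re P+C\varrho^{-2}\leq(h(\omega)-\epsilon)/\varrho .
\]
Suppose that $\omega\cdot(x-y)\geq sh(\omega)+r$ for $x\in X$ and $y\in Y$, where $s,r\geq0$. We conjugate by $e^{\omega\cdot x/\varrho}$, as in the Combes--Thomas argument, and use Duhamel's formula. With $\varrho=(r+s)^{1/2}$ this gives, for large $r+s$,
\[
\norm{\one_Xe^{-is(P(D)+U)}\one_Y}\leq e^{-(r+\epsilon s)/\varrho}+C_Ns\varrho^{-N}=\cO((r+s)^{-\infty}).
\]
The left-hand side is always at most $1$. Now integrate, using $G_P=i\int_0^\infty e^{-is(P(D)+U)}ds$. For the slab take $\omega=-e$ and $s\geq CR$. For the first estimate choose $\Gamma$ with $\mathcal V$ in its interior, so that $\dist(x-y,s\mathcal V)\geq c(|x-y|+s)$ when $x-y\notin\Gamma$.
\end{proof}

If $w_1+\dots+w_m=w$, then $\sum_j|w_j|\leq C|w|+C\sum_{w_j\notin\Gamma}|w_j|$. So a closed chain of cubes with a long step also has a long step outside $\Gamma$. Consequently
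\begin{equation}\label{loop}
\sum_{x_1,\dots,x_{m-1}}\ \prod_{j=1}^m\jp{x_j-x_{j-1}}^{N}\norm{\one_{x_{j-1}}X_j\one_{x_j}}\leq C_{N,m}
\end{equation}
when $x_0-x_m$ is bounded and each $X_j$ is either short or the resolvent of a drift in one fixed direction. For a factor $b(D)$ with $b\in C_0^\infty$ we may use the trace norm.

\begin{lemma}\label{frozen}
Let $P$ and $Q$ be both small, both elliptic, or both drifts in the same direction. Then for $\im z>0$
\[
\Tr_\chi(G_P-G_Q)=\frac1{(2\pi\hbar)^d}\int_{\R^{2d}}\Big(\frac{\chi}{P+V-z}-\frac{\chi}{Q+V-z}\Big)dxdp+\cO(\hbar^{1-d}).
\]
\end{lemma}

\begin{proof}
We have $G_P-G_Q=G_P(Q-P)(D)G_Q$ with $Q-P\in C_0^\infty$. In the trace over a cube $Q_y$ meeting $\supp\chi/\hbar$, replace $U$ by the constant $V(\hbar x_0)-z$, where $x_0\in Q_y$. By the resolvent identity, \eqref{Ubounds} and \eqref{loop}, the error is $\cO(A(y))$. Average over $x_0$ with weight $\chi(\hbar x_0)$ and sum over $y$.
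\end{proof}

\subsection{Local resolvent estimates}

\begin{lemma}\label{lap}
Let $\cR$ be $G$, or $G_P$ with $P$ admissible or simple. For $X=B(y,R)$ with $R\geq1$ we have
\begin{equation}\label{lapeq}
\norm{\one_X\cR\one_X}\leq CR,\qquad\norm{\jp{\eta(x-y)}^2\cR\one_y}\leq C\eta^{-1/2},\qquad\norm{\one_X\cR\one_y}\leq C\sqrt R .
\end{equation}
\end{lemma}

\begin{proof}
For simple symbols the first estimate follows from Lemma~\ref{drift}. Otherwise take a finite smooth partition of unity $\sum\psi_i(p)=1$ such that the symbol agrees with a simple symbol $P_i$ on $\supp\psi_i$. Then
\begin{equation}\label{param}
\cR=\sum_iG_{P_i}\psi_i(D)-\sum_iG_{P_i}\big([\psi_i(D),U]-\psi_i(D)\cB\big)\cR ,
\end{equation}
where $\cB$ is absent for $\cR=G_P$. The operator $\psi_i(D)$ is an integral of translations against a finite measure, and the bracket is of size $A$. By \eqref{diss}, the number $m=\norm{\one_X\cR\one_X}$ therefore satisfies $m\leq CR+C\sqrt{Rm}$. This proves the first estimate.

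Now \eqref{diss} gives $\norm{\cR\one_y}\leq C\eta^{-1/2}$. Each commutator with $x$ costs a factor $C/\eta$, which gives the second estimate. This implies the third if $R\geq1/\eta$. If $R<1/\eta$, put $z'=z+i\tau_0/R$ and write $\cR(z)=\cR(z')+(z-z')\cR(z)\cR(z')$. Apply the second estimate to $\cR(z')$, and the first to $\cR(z)$ on the balls $B(y,2^jR)$.
\end{proof}

By \eqref{diss} and a dyadic decomposition we also obtain
\begin{equation}\label{AH}
\norm{(A+\eta)^{1/2}\cR v}\leq C\sqrt R\,\norm{\jp{(x-y)/R}v}.
\end{equation}

The next lemma says that a wave does not come back at intermediate scales. We fix $\tau$ and $t$ and put
\[
z_1=iK\hbar,\qquad z_2=i/R,\qquad\triangle F=F(z_1)-F(z_2).
\]
In the rest of this section $o(\cdot)$ refers to the limit where first $\hbar\to0$ and then $K,R\to\infty$.

\begin{lemma}\label{noreturn}
Let $P$ be admissible or small. Let $y$ be a regular point of $J$ or a point outside $J$, and move the origin to $y/\hbar$. For every fixed $x$ and every compactly supported $v\in L^2$ we have
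\[
\norm{A^{1/2}\triangle G_Pv}+\norm{\one_x\triangle G_Pv}=o(1).
\]
\end{lemma}

\begin{proof}
For small $P$ we have $\norm{\triangle G_P}\leq C|z_1-z_2|$, so let $P$ be admissible. For fixed $r\geq1$ and $\delta>0$, and small $\hbar$,
\begin{equation}\label{far}
\hbar\norm{G_P\one_{B(0,r)}}^2+\norm{\one_{\{|x|\geq\delta/\hbar\}}A^{1/2}G_P\one_{B(0,r)}}^2\leq C_\delta\,r\hbar/\eta .
\end{equation}
Indeed, if $\theta$ is a cut-off on the scale $\delta/\hbar$ which vanishes near $0$, then $\theta G_P\one_{B(0,r)}=G_P[P(D),\theta]G_P\one_{B(0,r)}$, and we use \eqref{diss} and \eqref{lapeq}. The same holds for $G_P^*$. Note that $\hbar/\eta=o(1)$ at both $z_1$ and $z_2$.

If $y\notin J$, then $A\leq C\hbar$ for $|x|\leq\delta/\hbar$ and small $\delta$. Hence $\norm{A^{1/2}G_P(z_j)v}=o(1)$. The second sum in \eqref{param} therefore contributes $o(1)$ to $\one_x\triangle G_Pv$. The first contributes $\cO(|z_1-z_2|)$, by \eqref{loop}.

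Now let $y\in J$. Then $A$ is locally bounded below, so it suffices to treat the first term.

\emph{Step 1.} Fix $L\geq1$ and $\psi_\pm\in C_0^\infty(\{\pm p_n>0\})$, and let $X_\pm=\{|x|\leq LR,\ \pm x_n>0\}$. We claim that at $z_1$ and $z_2$
\begin{equation}\label{outgoing}
\norm{A^{1/2}G_P\psi_\pm(D)\one_{X_\pm}}+\norm{\one_{X_\mp}\psi_\pm(D)G_PA^{1/2}}=o(\sqrt R).
\end{equation}
Consider the first norm with the upper sign. Let $Q=P^\theta$ be a drift in the direction $n$ which equals $P$ on $\supp\psi_+$. Since $G_P\psi_+=\psi_+G_Q+G_P[\psi_+,U]G_Q$, the norm is at most $C\norm{A^{1/2}G_Q\one_{X_+}}$.

The part of $X_+$ with $x_n\leq\epsilon R$ contributes at most $C\sqrt{\epsilon R}$, by the slab estimate and \eqref{diss}. Let $X'$ be the rest of $X_+$, and let $Y=\{|x_n|\leq\epsilon'(R+|x|)\}$ with $\epsilon'$ small in terms of $\epsilon$, $L$ and $\Gamma$. For $x\in Y$ and $x'\in X'$ we have $x_n-x_n'\leq\epsilon'|x-x'|-\epsilon R/2$. So $\norm{\one_YG_Q\one_{X'}}=\cO(R^{-\infty})$ by \eqref{cone}. Since $y$ is regular, there is $\delta>0$ such that
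\[
A(x)\leq C\hbar+C(R+|x|)^{-6}\qquad\text{for }x\notin Y,\ |x|\leq\delta/\hbar .
\]
By \eqref{far} and \eqref{lapeq}, the complement of $Y$ contributes $o(\sqrt R)$. As $\epsilon$ is arbitrary, the claim follows. The other three cases are obtained by changing the sign of $n$ and by taking adjoints, which replaces $\Gamma$ by $-\Gamma$.

\emph{Step 2.} Let $u=G_P(z_2)v$ and $\epsilon>0$. We claim that $\psi_\pm$ can be chosen, with values in $[0,1]$, so that $\psi_0=1-\psi_+^2-\psi_-^2$ satisfies
\begin{equation}\label{grazing}
\norm{\psi_0(D)u}\leq(\epsilon+o(1))\sqrt R .
\end{equation}
As $\hbar\to0$, $u$ converges in $L^2$ to the solution of
\[
(P(D)+V^\flat-\tau a_0-i/R)u^\flat=v,\qquad V^\flat=V^\pm(y)\text{ for }\pm x_n>0 .
\]
The imaginary part gives $\norm{\jp{x_n}^{-3}u^\flat}+R^{-1/2}\norm{u^\flat}\leq C\norm{\jp{x_n}^3v}$. At the cost of $\epsilon\sqrt R$ we may thus assume that $\hat v$ vanishes when the tangential momentum $p'$ is near one of the spheres $|p'|^2=-V^\pm$. The same then holds for $\hat u^\flat$. We can now choose $\psi_\pm$ so that $|P+V^\pm|\geq c(1+|P|)$ on the part of $\supp\psi_0$ lying over the remaining $p'$.

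Let $\theta_+(x_n)+\theta_-(x_n)=1$ be smooth, with $\theta_\pm=1$ for $\pm x_n\geq1$. By the equation and the weighted bound, $(P(D)+V^\pm-i/R)\theta_\pm u^\flat$ is bounded uniformly in $R$. The bound holds in $L^2$ if $P$ is bounded, and in $H^{-1}$ otherwise. Hence $\psi_0(D)u^\flat$ is bounded in $L^2$, and \eqref{grazing} follows.

\emph{Step 3.} We have $\triangle G_Pv=(z_1-z_2)G_P(z_1)u$, so we need $\norm{A^{1/2}G_P(z_1)u}=o(R)$. Decompose
\[
u=\psi_0u+\sum_\pm\psi_\pm\big(\one_{X_\pm}+\one_{X_\mp}+\one_{\{|x|>LR\}}\big)\psi_\pm u .
\]
By \eqref{lapeq}, $\norm{\jp{x/R}^2\psi u}\leq(C+o(1))\sqrt R$ for $\psi=\psi_0,\psi_\pm$, with $C$ independent of $\epsilon$. By \eqref{AH}, \eqref{grazing} and interpolation, the first term contributes $(C\sqrt\epsilon+o(1))R$. The last contributes $(C/L+o(1))R$. The two middle terms contribute $o(R)$, by the first and the second part of \eqref{outgoing} respectively. Finally let $\epsilon\to0$ and $L\to\infty$.
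\end{proof}

\subsection{The model problem}

Fix a real $\phi_*\in C_0^\infty$ with $P_*=p^2+\phi_*\geq C_0+2$, and put $G_*=G_{P_*}$. Define
\begin{equation}\label{rho}
\rho(z)=\Tr_\chi(G-G_*)-\frac1{(2\pi\hbar)^d}\int_{\R^{2d}}\Big(\frac\chi{p^2+V-z}-\frac\chi{P_*+V-z}\Big)dxdp
\end{equation}
and $\cN(z)=\hbar^{d-1}\int_0^z\rho(w)\,dw$. The phase-space integral is smooth up to the real axis, because $|V|\geq2c_0$. Both functions are holomorphic in $z$ and $\tau$.

\begin{thm}\label{model}
Under Assumption~\ref{M} we have $|\cN(z)|\leq C$. For fixed $\tau$ and $t$ we have $\triangle\cN=o(1)$.
\end{thm}

\begin{proof}
Call a function $r(z)$ \emph{negligible} if $r=F'+\cO(\hbar^{1-d}(1+\hbar\eta^{-2}))$, where $F$ is holomorphic, $|F|\leq C\hbar^{1-d}$ and $\triangle F=o(\hbar^{1-d})$. It suffices to show that $\rho$ is negligible. The theorem then follows by integrating along the segments from $z$ and from $0$ to $i\tau_0/2$, and from $z_1$ to $z_2$.

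\emph{Step 1: perturbations of size $A$.} Let $L_0$ be $P(D)+U$, with $P$ admissible or small, or a direct sum of two such operators. Let $\cW$ be of size $A$ and independent of $z$, and suppose that $L_s=L_0+s\cW$ has imaginary part at most $-c(A+\eta)$ for $0\leq s\leq1$. Suppose also that, with the origin moved to $y/\hbar$, the operators $A(x)^{-1}\cW\one_x$ converge in trace norm as $\hbar\to0$, for regular $y\in J$ and almost every $y\notin J$. Put $\cR_s=L_s^{-1}$. We claim that $\Tr_\chi(\cR_1-\cR_0)$ is negligible.

From $\cR_s=\cR_0-s\cR_0\cW\cR_s$ we get the first estimate of \eqref{lapeq} for $\cR_s$, by the same quadratic inequality as before. By cyclicity,
\[
\Tr_\chi(\cR_1-\cR_0)=-\int_0^1\Tr[\cR_s\chi\cR_s\cW]\,ds=-\partial_z\int_0^1\Tr[\chi\cR_s\cW]\,ds-\int_0^1\Tr\big[[\cR_s,\chi]\cR_s\cW\big]ds .
\]
We have $|\Tr[\chi\cR_s\cW]|\leq C\hbar^{1-d}$. The last term is $\cO(\hbar^{2-d}\eta^{-2})$, since
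\[
\norm{\one_x[\cR_s,\chi]\cR_s\one_y}\leq\norm{\one_x\cR_s}\,\norm{[L_s,\chi]\cR_s}\,\norm{\cR_s\one_y}\leq C\hbar\eta^{-2}.
\]
The resolvent identity gives $\triangle\cR_s=(1-s\cR_s(z_1)\cW)\,\triangle\cR_0\,(1-s\cW\cR_s(z_2))$. Therefore
\[
\Tr[\chi\triangle\cR_s\cW]=\Tr[\chi(1-Z_1)Y(1-Z_2)],
\]
where $Y=A^{1/2}\triangle\cR_0\cW A^{-1/2}$ and $Z_j=sA^{1/2}\cR_s(z_j)\cW A^{-1/2}$. By \eqref{diss}, $\norm{Z_j}\leq C$ and $\norm{Z_j}_2^2\leq C\hbar^{1-d}$. The functions $\norm{Y\one_x}_2^2/A(x)$ and $\Tr[\chi Y\one_x]/A(x)$ are bounded. By Lemma~\ref{noreturn} they are $o(1)$ at almost all points occurring in \eqref{dom}. Hence $\norm Y_2^2$ and $\Tr[\chi Y]$ are $o(\hbar^{1-d})$, which proves the claim.

In particular, taking $\cW=-\cB$ shows that $\Tr_\chi(G-G_{p^2})$ is negligible. The required convergence holds at the Lebesgue points of the $\gamma_j$, and trivially on $J$.

\emph{Step 2: cutting momentum space.} Choose $b_1,\dots,b_m\geq0$ in $C_0^\infty$ with $\sum b_j>0$ on $\{p^2\leq C_0+1\}$. We take $b_1$ small and supported near $0$, and each other $b_j$ supported in a ball whose closure does not contain $0$. Put $P_0=p^2$ and $P_j=P_{j-1}-ib_j$. These symbols are admissible, and $P_m$ is elliptic.

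Fix $j$, and let $\theta=1$ near $\supp b_j$, with slightly larger support. Put $Q=\theta P_0$ if $j=1$ and $Q=P_{j-1}^\theta$ otherwise, and put $Q'=Q-ib_j$. Then $Q$ and $Q'$ are both small or both drifts in the same direction. Let $O(p)$ be the rotation of $\mathbb C^2$ by a smooth angle which is $\pi/2$ on $\supp b_j$ and $0$ outside $\{\theta=1\}$. Where the angle takes any other value, all four symbols coincide. Hence
\[
O^*(P_{j-1}\oplus Q')O=P_j\oplus Q .
\]
With $O=O(D)$, let
\[
L_0=(P_j\oplus Q)(D)+U,\qquad L_1=O^*\big((P_{j-1}\oplus Q')(D)+U\big)O=L_0+O^*[U,O].
\]
Since $O$ is unitary and short, $O^*AO\geq cA$. So Step 1 applies with $\cW=O^*[U,O]$. The convergence holds at regular points, and at those points where $V$ is differentiable which are Lebesgue points of $\gamma$.

For $X=G_{P_{j-1}}\oplus G_{Q'}$ we have $\cR_1=O^*XO$. Since $O-1$ is locally trace class, cyclicity gives
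\[
\Tr_\chi(O^*XO-X)=\Tr[(O\chi O^*-\chi)X]=\cO(\hbar^{1-d}),
\]
because $O\chi O^*-\chi$ is of size $A$. It follows that
\[
\Tr_\chi(G_{P_{j-1}}-G_{P_j})-\Tr_\chi(G_Q-G_{Q'})
\]
is negligible. The pairs $(P_{j-1},P_j)$ and $(Q,Q')$ have the same phase-space integral. We apply Lemma~\ref{frozen} to each pair $(Q,Q')$ and to $(P_m,P_*)$, and sum over $j$. This shows that $\rho$ is negligible.
\end{proof}

\section{Towards a proof of the main theorem}\label{proof}

\subsection{Localisation of traces}

We first record a form of elliptic regularity. Let $X$ be a bounded operator with range in $H^2$, and suppose that $(D^2+U)X=TX$ on $B(y,d)$. Then
\begin{equation}\label{ellreg}
\norm{\one_yX}_1\leq C\norm{\one_{B(y,d)}X}+C\norm{\one_{B(y,d)}TX}_1 .
\end{equation}
Indeed, for cut-offs in this ball with $\theta'=1$ near $\supp\theta$ we have
\[
\theta X=(D^2+1-z)^{-1}\big(\theta(1-z-U)+[D^2,\theta]\big)\theta'X+(D^2+1-z)^{-1}\theta TX .
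\]
The factor in front of $\theta'X$ lies in the Schatten class of order $d+1$, uniformly also for large $\im z$. We iterate this identity $d+1$ times.

\begin{lemma}\label{compare}
Let $\Omega_1\Subset\Omega_0$ be open sets containing $\supp\zeta$ and $\supp\chi$. Let $\mathcal Y$ be a bounded operator with $\one_{\Omega_0/\hbar}\mathcal Y=\mathcal Y\one_{\Omega_0/\hbar}=0$ and $\im(U+\mathcal Y)\leq-c\eta$. Put $\cG=(D^2+U-\cB+\mathcal Y)^{-1}$. For balls $X,X'\subset\Omega_1/\hbar$ with radii $R,R'\geq1$ we have
\[
\norm{\one_X(\cG-G)\one_{X'}}\leq C\hbar^2\eta^{-2}\sqrt{RR'},\qquad|\Tr_\chi(\cG-G)|\leq C\hbar^{2-d}\eta^{-2}.
\]
The constants do not depend on $\mathcal Y$. The estimates remain true for $|\re z|\leq\tau_0$ and arbitrarily large $\im z$.
\end{lemma}

\begin{proof}
Take macroscopic cut-offs in $\Omega_0$ with $\theta_1=1$ near $\overline\Omega_1$ and $\theta_2=1$ near $\supp\theta_1$. They commute with $\cB$ and annihilate $\mathcal Y$. Two applications of the resolvent identity give
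\[
\one_X(\cG-G)\one_{X'}=-\one_XG[D^2,\theta_1]\,\cG\,[D^2,\theta_2]G\one_{X'} .
\]
Now use $\norm\cG\leq C/\eta$ and $\norm{\jp DG\one_{X'}}\leq C\sqrt{R'/\eta}$, together with the adjoint estimate. The trace estimate follows from \eqref{ellreg}, applied to $(\cG-G)\one_y$ with $T=\cB$. If $\hbar$ is not small, we use cubes and balls of a smaller fixed size in this last step.
\end{proof}

Let $H_{\tau,t}=D^2+U+z-\cB$, with $U$ and $\cB$ as in \eqref{U}. For real $V$, $\tau$ and $t$ this operator is self-adjoint, and we put
\[
\mathcal E(g)=\hbar^{d-1}\Big(\Tr[\chi g(H_{\tau,t})]-\frac1{(2\pi\hbar)^d}\int_{\R^{2d}}\chi\,g(p^2+V)\,dxdp\Big).
\]
Fix a smooth non-increasing $f$ with $f=1$ on $(-\infty,-1]$ and $f=0$ on $[1,\infty)$, and let $f_R(E)=f(RE)$. The next lemma does not need the lower bound on $|V|$.

\begin{lemma}\label{smooth}
Let $V$ be real and let $\chi=1$ near $J$. For fixed $R\geq1$, the quantity $\mathcal E(f_R)$ is bounded locally uniformly in $\tau$ and $t$, and
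\[
\lim_{\hbar\to0}\mathcal E(f_R)=S_R(\tau)-\frac1{(2\pi)^d}\int_{\R^{2d}}\chi\,(\tau+t\beta)f_R'(p^2+V)\,dxdp .
\]
Here $|S_R(\tau)-S_R(0)|\leq C|\tau|$ uniformly in $R$, and $S_R(0)\to S$ as $R\to\infty$.
\end{lemma}

\begin{proof}
Put $e(y)=\Tr[\one_yf_R(H_{\tau,t})]$ and $e_0(v)=(2\pi)^{-d}\int f_R(p^2+v)\,dp$. Since the cube is symmetric,
\[
\mathcal E(f_R)=\hbar^{d-1}\int\chi(\hbar y)\big(e(y)-e_0(V(\hbar y))\big)dy+\cO(\hbar).
\]
Cut off $f_R$ below the spectrum, and take $\phi_*$ so large that $G_*$ is holomorphic near the support of an almost analytic extension $\tilde f_R$. The Helffer--Sj\"ostrand formula gives
\[
f_R(H_{\tau,t})=\frac1\pi\int\bar\partial\tilde f_R(z)\,G\,(\phi_*(D)+\cB)\,G_*\,L(dz).
\]
Both resolvents are short, with constants polynomial in $1/|\im z|$, and the middle factor is locally trace class. Freezing the coefficients shows that $|e(y)-e_0(V(\hbar y))|\leq CA(y)$ on $\supp\chi/\hbar$. This proves the bound, and we may use \eqref{dom}.

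Let $y\notin J$ be a point of differentiability of $V$ and a Lebesgue point of $\gamma$ and the $\gamma_j$, and move the origin to $y/\hbar$. Then $\hbar^{-1}(H_{\tau,t}-D^2-V(y))$ converges to $\nabla V(y)\cdot x-\tau-t\beta(y,D)$, strongly on each cube and with polynomial bounds. So $\hbar^{-1}(e-e_0)$ converges to the first variation. The odd term contributes nothing, and the others give the stated integral.

At a regular $y\in J$ the operator converges to $|D'|^2+h_\tau$, where $h_\tau=D_n^2+V^\flat-\tau a_0$. The inner integral in \eqref{dom} therefore converges to
\[
\frac1{(2\pi)^{d-1}}\int_{\R^{d-1}}\int_\R\Big(f_R(h_\tau+q^2)(s,s)-\frac1{2\pi}\int_\R f_R(p_n^2+q^2+V^\flat(s))\,dp_n\Big)ds\,dq .
\]
The average over the symmetric cube does not affect this integral. Its integral over $J$ is $S_R(\tau)$. Since $d\geq3$, we have $\int|f_R'(E+q^2)|\,dq\leq C\one_{\{E\leq1\}}$ on the spectrum of $h_\tau$. So the derivative in $\tau$ is at most $C\Tr[a_0\one_{(-\infty,1]}(h_\tau)]\leq C$.

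For $\tau=0$, put $k_\pm=\sqrt{z-V^\pm}$. For $\pm s>0$ the diagonal of $(h_0-z)^{-1}$ is
\[
\frac i{2k_\pm}\Big(1\pm\frac{k_+-k_-}{k_++k_-}e^{2ik_\pm|s|}\Big).
\]
The integral of the reflected part over $\R$ equals $-\partial_z\log\frac{k_++k_-}{2\sqrt{k_+k_-}}$. At $z=E+i0$ this logarithm has imaginary part $-\pi\xi_y(E)$. Hence
\[
S_R(0)=-\frac1{(2\pi)^{d-1}}\int_J\iint f_R'(E)\,\xi_y(E-q^2)\,dE\,dq\,d\HH(y)\to S .\qedhere
\]
\end{proof}

For $R\geq1/\tau_0$ put $\mathcal D_R(\tau,t)=\int f'(E)\,\cN(E/R)\,dE$. The link between Theorem~\ref{model} and the counting function is the identity
\begin{equation}\label{stone}
\pi^{-1}\im\mathcal D_R(\tau+i0,t)=\mathcal E(g_0)-\mathcal E(f_R)
\end{equation}
of distributions in $\tau$, for real $V$. We use it in two cases. If $J=\emptyset$, then $\tau$ only shifts the spectral parameter, and \eqref{stone} is Stone's formula.

In the second case the spectrum near $[-\tau_0,\tau_0]$ is discrete. For fixed $\hbar$ and $t$, and near a real $\tau$, analytic perturbation theory shows that $\Tr_\chi(G-G_*)$ is a finite sum $\sum_jw_j(\tau)/(E_j(\tau)-z)$ plus a holomorphic function. The functions $w_j$ and $E_j$ and the holomorphic part are real for real arguments, and $E_j'<0$. The integral in $z$ has only logarithmic singularities, and its imaginary part gives \eqref{stone}.

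\begin{lemma}\label{cell}
There is $\epsilon_0>0$ with the following property. Let $\hbar\leq1$ and $\mathsf H=-\hbar^2\Delta+\mathsf V$, where $\mathsf V$ is a bounded self-adjoint operator which acts on $L^2(B(0,2))$ as multiplication by $V+w$. Suppose that $\frac12\leq|V|\leq2$, $|\nabla V|\leq1$ and $|w|\leq\epsilon_0\hbar$ on this ball. Then for $0\leq\chi\in C_0^\infty(B(0,1))$
\[
\Big|\Tr[\chi g_0(\mathsf H)]-\frac1{(2\pi\hbar)^d}\int_{\R^{2d}}\chi\,g_0(p^2+V)\,dxdp\Big|\leq C\hbar^{1-d},
\]
where $C$ depends only on $d$ and on bounds for $\chi$ and its derivatives.
\end{lemma}

\begin{proof}
Extend $V$ to a real potential satisfying Assumption~\ref{M} with $J=\emptyset$. Take $\zeta=0$, $t=\epsilon_0\leq\tau_0$ and $\gamma=-w\one_{B(0,2)}/(\epsilon_0\hbar)$. Let $\varphi\geq0$ be a smooth bump of integral one supported in $(0,\tau_0/2)$ or in $(-\tau_0/2,0)$. Then $g(E)=\int\varphi(\tau)g_0(E-\hbar\tau)\,d\tau$ is a majorant or a minorant of $g_0$. By \eqref{stone}, \eqref{bv}, Theorem~\ref{model} and Lemma~\ref{smooth}, the stated estimate holds with $g(H_{0,t})$ in place of $g_0(\mathsf H)$.

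The function $g$ has an almost analytic extension which equals $g(\re z)$ for $|\im z|\geq\hbar$. We can choose it with $\bar\partial\tilde g$ supported in $|\re z|\leq\tau_0\hbar/2$ and bounded by $C_N\hbar^{-1}\min(1,|\im z|/\hbar)^N$. Then
\[
g(E)-\frac12=\lim_{Y\to\infty}\frac1\pi\int_{|\im z|<Y}\frac{\bar\partial\tilde g(z)}{E-z}\,L(dz)
\]
boundedly in $E$. Split the spectral parameter between $\hbar\tau$ and $z$ in Lemma~\ref{compare}. The local traces of the resolvents of $\mathsf H$ and $H_{0,t}$ then differ by at most $C\hbar^{2-d}|\im z|^{-2}(1+\hbar/|\im z|)^m$ for some $m$. Hence the local traces of $g(\mathsf H)$ and $g(H_{0,t})$ differ by $\cO(\hbar^{1-d})$.
\end{proof}

\subsection{The contribution of closed orbits}\label{setup}

Now let $V$ satisfy Assumption~\ref{A}. By the IMS formula, changing $V$ where it stays above $\nu$, away from $J$, affects the counting function by no more than an energy shift $\pm C\hbar^2$. Our proof allows shifts of size $o(\hbar)$. We may therefore assume that $\Omega=\R^d$ in $iii)$ and that $V=\nu$ outside a ball.

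Fix a weight $\beta_*$ and a small $\delta>0$. Put $\varepsilon(\delta)=\delta+|\{0<|V|<6\delta\}|$, which tends to zero with $\delta$. We choose $\beta$ of the form \eqref{beta} with
\[
\gamma=\delta+C_1\delta^{-1/2}\one_{\{|V|<6\delta\}},
\]
where $C_1$ is large and independent of $\delta$. We take $0\leq\zeta\leq1$ supported in $\{|V|>4\delta\}$ and equal to $1$ on $\{V\leq-5\delta\}$. Using a fine partition of unity in $p$, we choose $\gamma_j\geq0$ and $\phi_j$ such that $\beta_*\leq\sum\gamma_j\phi_j^2\leq\beta_*+\delta$ on $\Sigma\cap\{V\leq-4\delta\}$. Then
\begin{equation}\label{betaprop}
\beta\geq\delta,\qquad\beta\geq\beta_*\ \text{on }\Sigma\cap\{V\leq-\tfrac\delta2\},\qquad\int\beta\,d\mu_\Sigma\leq\int\beta_*\,d\mu_\Sigma+C\varepsilon(\delta).
\end{equation}
Also $H_{\tau,t}=H_{\tau,0}-t\hbar\mathbf b$, where the operator $\mathbf b$ is bounded and non-negative.

Take a smooth partition $1=\chi+\chi_{\rm low}+\chi_{\rm out}$ into non-negative functions. Here $\chi_{\rm low}$ equals $1$ on $\{|V|\leq\delta\}$, is supported in $\{|V|<2\delta\}$ and varies on the scale $\delta$. The function $\chi_{\rm out}$ equals $1$ near infinity and vanishes on a large ball.

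The potential $V-i(\delta/4-|V|)_+$ satisfies Assumption~\ref{M} and equals $V$ on the open set $\Omega_0=\{|V|>\delta/4\}$, which contains $J$. Let $\cG=(H_{\tau,t}-z)^{-1}$ and $\cG_*$ be the analogues of $G$ and $G_*$ for the true potential $V$. By shortness and \eqref{ellreg}, $\Tr_\chi(\cG_*-G_*)=\cO(\hbar^\infty)$. From now on $\rho$, $\cN$ and $\mathcal D_R$ are defined with $\cG-\cG_*$, so that \eqref{stone} holds. By Lemma~\ref{compare}, Theorem~\ref{model} remains valid. The first and third estimates in \eqref{lapeq} hold for $\cG$ over compact subsets of $\Omega_0$, and \eqref{diss} holds for $\cG$ everywhere.

We extend $\rho$ by zero to $\hbar|t|>\tau_0$. For such $t$ the bounds on $\cG$ used below are trivial, because $\norm\cG\leq C/\hbar$ and the constants may grow polynomially in $t$.

\begin{proposition}\label{gap}
Suppose that $\oint\beta_*\,ds\geq1$ for almost every closed orbit. Fix $\tau$ and $\kappa\geq0$, and let $z=i\kappa\hbar$. Then $|\rho'(z)|\leq C\hbar^{-d-1}$, and
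\[
\lim_{\hbar\to0}\hbar^{d+1}\int\varphi_1(t)\rho'(z)\,dt=0\qquad\text{whenever }\hat\varphi_1\in C_0^\infty(-1,1).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to a scalar product.} With $T_*=\phi_*(D)+\cB$ we have
\[
\cG-\cG_*=\cG_*T_*\cG_*+\cG_*T_*\cG T_*\cG_* .
\]
Hence $\rho'=\Tr[T_*\cG_*\chi\cG_*T_*\cG^2]+\cO(\hbar^{-d})$. Over compact subsets of $\Omega_0$ we have $\norm{\one_x\cG^2\one_y}\leq C/\hbar$, and this gives the bound.

Approximate $\chi$ in $L^1$ by a sum of squares of cut-offs with small supports in $\supp\chi\setminus J$, and freeze the potential in $\cG_*$ on each support. By the same bound, the error in $\hbar^{d+1}\rho'$ is an arbitrarily small multiple of a fixed polynomial in $t$. It therefore suffices to treat $\Tr[T^*\cG^2T]$, where $T=\phi(D)\chi_1(\hbar x)$ with $\phi,\chi_1\in C_0^\infty$ and $\supp\chi_1\subset\supp\chi\setminus J$.

By mollifying the Fourier transform of a weak limit, it also suffices to take $\varphi_1=e^{-i\sigma_0t}\varphi_0^2$. Here $\varphi_0$ is real, $\hat\varphi_0\in C_0^\infty(-\epsilon,\epsilon)$ and $|\sigma_0|<1-4\epsilon$. Define
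\[
\Psi(\sigma)=\frac{\hbar^{(d+1)/2}}{\sqrt{2\pi}}\int e^{-it\sigma}\varphi_0(t)\,\cG T\,dt ,
\]
and define $\Psi'$ in the same way with $\cG^*$. We identify these operators with their kernels, which are functions of $(x,y,\sigma)$. They are bounded in $L^2$, together with their $\sigma$-derivatives. Since $\mathbf b\geq0$, the resolvent $\cG$ is bounded and holomorphic for $\im t>0$. So $\Psi$ vanishes for $\sigma<-\epsilon$, and $\Psi'$ vanishes for $\sigma>\epsilon$. By Plancherel's theorem we must show that
\begin{equation}\label{pairing}
\int\langle\Psi'(\sigma-\sigma_0),\Psi(\sigma)\rangle\,d\sigma\to0 .
\end{equation}

\emph{Step 2: the semiclassical measure.} Pass to a subsequence along which $\Psi$ and $\Psi'$ have semiclassical measures $\mu$ and $\mu'$. The variables are $(x,p,y,q,\sigma)$, corresponding to $(\hbar x,D_x,\hbar y,-D_y,\sigma)$. We have
\begin{equation}\label{eqPsi}
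(H_{\tau,0}-z)\Psi-i\hbar\mathbf b\,\partial_\sigma\Psi=\hbar^{(d+1)/2}\hat\varphi_0(\sigma)T ,
\end{equation}
with the unitary Fourier transform. The right-hand side is $\cO(\hbar^{1/2})$. It is microlocally $\cO(\hbar^\infty)$ outside
\[
Z=\{x=y\in\supp\chi_1,\ p=q,\ |\sigma|\leq\epsilon\}.
\]
By \eqref{diss}, $\norm{a^{1/2}\Psi}=\cO(\hbar^{1/2})$. Hence $\norm{(D_x^2+V(\hbar x))\Psi}=\cO(\hbar^{1/2})$. It follows that no mass escapes to infinity for bounded $\sigma$, and that $p^2+V(x)=0$ on $\supp\mu$ away from $J$.

The identity $\cG=\cG_*+\cG_*T_*\cG$ and the bound $\norm{\one_x\cG}\leq C\hbar^{-1/2}$ give, over compact subsets of $\Omega_0$,
\begin{equation}\label{cube}
\norm{\one_{x_0}\Psi}^2+\norm{\one_{x_0}D_x\Psi}^2\leq C\hbar^d .
\end{equation}
So the $x$-marginal of $\mu$ has bounded density there, and $\mu(\{x\in J\})=0$. If $\Psi_1$ and $\Psi_2$ satisfy \eqref{cube}, then Sobolev's inequality gives
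\begin{equation}\label{sob}
|\langle\Psi_1,w(x)\Psi_2\rangle|\leq C\hbar^d\int\norm w_{L^d(Q_{x_0})}\,dx_0 .
\end{equation}

For $\theta\in C_0^\infty$, the operator $\one_{B(x_0,R)}\theta(R(D-p_0))\jp{(x-x_0)/R}^N$ has Hilbert--Schmidt norm $\cO(1)$. Together with the adjoint of \eqref{AH}, this gives $\norm{\one_{B(x_0,R)}\theta(R(D_x-p_0))\Psi}^2\leq CR\hbar^d$. So $\mu$ restricted to $|p-p_0|<1/R$ has $x$-density at most $CR^{1-d}$. We also apply the third estimate in \eqref{lapeq}. The two results are
\begin{equation}\label{mubounds}
(x,p)_*\mu\leq C\mu_\Sigma\ \text{ on }\{|V|\geq\delta/2\},\qquad\mu(\{|x-y|<r\})\leq Cr .
\end{equation}

\emph{Step 3: transport away from $J$.} Put $\cX=2p\cdot\nabla_x-\nabla V\cdot\nabla_p+\beta\partial_\sigma$ and $\kappa'=\kappa+\im\tau$. Let $\alpha$ be a real test function supported in $\{x\in\Omega_0\setminus J\}\setminus Z$. We may take it to be a product of functions of the separate variables. Pair \eqref{eqPsi} with $\mathrm{Op}(\alpha)\Psi$, take the imaginary part and multiply by $2/\hbar$. In the limit we obtain
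\begin{equation}\label{transport}
\int\cX\alpha\,d\mu=2\kappa'\int\alpha\,d\mu .
\end{equation}
To justify the rough terms, write $g(D)$ as an integral of translations. Then $\hbar^{-1}[V(\hbar x),g(D)]$ is an integral of translations multiplied by difference quotients of $V$, and these quotients converge in $L^d_{loc}$. By \eqref{sob}, we may replace $\nabla V$, $\gamma$ and $\gamma_j$ by smooth functions which are close in $L^d_{loc}$. On the support of $\alpha$ we have $a=\cO(\hbar^6)$.

The identity \eqref{transport} also holds for $\alpha=\alpha(x,\sigma)$ supported in $\{|V|<\delta\}$, because such $\alpha$ commutes with $V$ and $\mathbf b$ is constant there. Choose a smooth $\vartheta\geq0$ supported in this set, with $\vartheta=2$ on $\{|V|\leq\delta/2\}$ and $|\nabla\vartheta|\leq C/\delta$. For $\sigma\geq-\epsilon$ put $\alpha=m(\sigma-\vartheta(x))$, where $m$ is smooth, non-increasing, positive on $(-\infty,-\epsilon)$ and zero elsewhere. On $\supp\mu\cap\supp\vartheta$ we have $|p|\leq\sqrt\delta$. So $\cX\alpha\leq0$ there if $C_1$ is large, and hence $\int\alpha\,d\mu=0$. Thus
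\begin{equation}\label{nolow}
\mu(\{|V|\leq\delta/2,\ \sigma<2-\epsilon\})=0 .
\end{equation}

\emph{Step 4: transport at $J$.} Near $\{x\in J\}$ define $\Lambda(\alpha)=\int(\cX\alpha-2\kappa'\alpha)\,d\mu$. This distribution is supported in $\{x\in J\}$. Multiply $\alpha$ by a cut-off to the $r$-neighbourhood of $J$, which has $\mu$-measure $\cO(r)$, and let $r\to0$. This gives $|\Lambda(\alpha)|\leq C\norm\alpha_\infty$, so $\Lambda$ is a finite measure.

Let $\pi_e$ be the orthogonal projection onto $e^\perp$, and let $\Lambda'$ be the image of $\Lambda$ under $p\mapsto\pi_{n(x)}p$. We claim that $\Lambda'\geq0$. Repeat the computation of Step 3 with
\[
\alpha=\psi(x)^2g(\pi_ep)^2h(y,q,\sigma)^2 ,
\]
where $\psi,g,h\in C_0^\infty$ and $\psi$ is supported near $J$. This is allowed because $D_x^2\Psi$ is bounded. The absorbing term $(\im\tau)a$ makes a non-negative contribution to $\Lambda(\alpha)$, up to a commutator of $a$ with $g(\pi_eD)$. The commutators of $g(\pi_eD)$ with $a$ and with $V(\hbar x)$ involve only translations by vectors $v\perp e$. We estimate them by \eqref{sob} and \eqref{dom}. In the blow-up at a regular point such a translation moves the interface by $v\cdot n$. Hence
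\[
\Lambda(\alpha)\geq-C\int\psi^2\,dx-C\int_J\psi^2|\pi_en|^{1/d}\,d\HH ,
\]
with $C$ independent of $\psi$ and $e$. This is an inequality between measures in $x$. We may therefore replace $\psi^2$ by the characteristic function of a Borel subset of $J$, and then the first integral disappears. Partition this subset into pieces on which $n$ is nearly constant, and choose $e$ accordingly on each piece. Refining the partition gives $\Lambda'\geq0$.

\emph{Step 5: orbits.} Let $\bT_J=\int\bT_{[p,\pi_{n(x)}p]}\,d\Lambda$, where only the variable $p$ moves along the segment. This finite vector measure is carried by $\{x\in J\}$, is parallel to $n(x)\cdot\nabla_p$, and satisfies $\partial\bT_J=\Lambda'-\Lambda$. Let $m(\sigma)$ be smooth and non-increasing, equal to $1$ for $\sigma\leq1$ and to $0$ for $\sigma\geq3/2$. Put
\[
\bT=m(\sigma)(\cX\mu+\bT_J).
\]
This measure has compact support. By \eqref{transport}, \eqref{nolow} and Step 4, $\partial\bT$ is a finite positive measure outside $Z$. If we cut off $\bT$ for $|x-y|<r$, the boundary has bounded mass, by \eqref{mubounds}. Letting $r\to0$ shows that $\partial\bT$ is a measure, whose negative part is carried by $Z$.

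We apply Theorem~\ref{smirnov}. The $\sigma$-component of $\mathbf C$ is non-negative and has integral $\partial\mathbf C(\sigma)=0$. Since $\beta\geq\delta$, the measure $\mathbf C$ is carried by $\{x\in J\}$. So $\mu$-almost every point lies on an arc which starts in $Z$ and follows $\bT$. On such an arc, define the time $ds$ as $\one_{\{x\notin J\}}|\cX|^{-1}$ times arclength. Then $(x,p)$ is an orbit, $(y,q)$ is constant, and $d\sigma=\beta\,ds$.

Let $g$ be the function from Definition~\ref{orbit} associated with the hypothesis on $\beta_*$. Call an orbit \emph{good} if $\int g\,ds<\infty$ and $V\leq-\delta/2$ at almost every time. By \eqref{mubounds} and \eqref{nolow}, almost every arc is good. Thus, for $\mu$-almost every point with $\sigma\leq1$, there is a good orbit from $(y,q)$ to $(x,p)$ with $\int\beta\,ds\leq\sigma+\epsilon$.

The same argument applies to $\mu'$, with $\cX$ replaced by $-\cX$. For $\mu'$-almost every point with $\sigma\geq-1$, there is a good orbit from $(x,p)$ to $(y,q)$ with $\int\beta\,ds\leq\epsilon-\sigma$.

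In \eqref{pairing} only $-\epsilon\leq\sigma\leq\sigma_0+\epsilon$ occurs. Suppose that $\mu$ and the translate of $\mu'$ by $\sigma_0$ are not mutually singular in this range. Then two such orbits have the same endpoints, with $x\neq y$ and $x,y\notin J$. They join to a good closed orbit, and by \eqref{betaprop}
\[
1\leq\oint\beta_*\,ds\leq\oint\beta\,ds\leq\sigma_0+2\epsilon<1 .
\]
This is impossible. So the two measures are mutually singular, which implies \eqref{pairing}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{main}]
We use the set-up of Section~\ref{setup}.

\emph{The outer region.} Let $\tau$ and $t$ be real. By the IMS formula, each normalised eigenfunction of $H_{\tau,t}$ with non-positive eigenvalue has mass $\cO(\hbar^2)$ on $\supp\chi_{\rm out}$. So $\Tr[\chi_{\rm out}g_0(H_{\tau,t})]=\cO(\hbar^{2-d})$.

\emph{The region near $V=0$.} In macroscopic units, $H_{\tau,t}$ acts on $\{|V|<4\delta\}$ as a Schr\"odinger operator with potential $V_\hbar=V-\hbar(\tau+t\gamma)+\cO(\hbar^6)$. For small $\hbar$, the Lipschitz constant of $V_\hbar$ is bounded independently of $\delta$ and $t$. Put $l=|V_\hbar|+C_2\hbar^{2/3}$. Cover $\supp\chi_{\rm low}$ with bounded overlap by balls $B(x_j,\epsilon_1l_j)$, where $l_j=l(x_j)$, and take a partition of unity adapted to them, as in \cite[Lemma 5.4]{Sob}. We choose $\epsilon_1$ small and then $C_2$ large.

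Rescaling a ball to unit size and dividing the operator by $l_j$ gives the parameter $\hbar_j=\hbar\epsilon_1^{-1}l_j^{-3/2}\leq1$. If $|V_\hbar(x_j)|\geq3l_j/4$, Lemma~\ref{cell} gives an error $C\hbar_j^{1-d}$. Otherwise $\hbar_j\geq c$, and we apply the lemma at the non-negative energy $V_\hbar(x_j)+l_j$. This shows that the local trace is $\cO(1)$, as is its phase-space integral. The total error is at most
\begin{equation}\label{lowsum}
C\sum_j\hbar_j^{1-d}\leq C\hbar^{1-d}\int_{\bigcup_jB(x_j,\epsilon_1l_j)}l(x)^{\frac{d-3}2}\,dx .
\end{equation}
For $d\geq4$ this is at most $(C\varepsilon(\delta)+o(1))\hbar^{1-d}$.

For $d=3$ the set $\{V=0\}$ needs a further argument. Fix a large $L$ and put $r=L\hbar^{2/3}$. Let $F_\hbar$ be the set of zeros $x$ of $V$ for which $|V_\hbar|\leq\epsilon_0\hbar^2r^{-2}$ on $B(x,2r)$. At almost every zero, $V$ is differentiable with $\nabla V=0$. Hence $|\{V=0\}\setminus F_\hbar|\to0$. For $x\in F_\hbar$, apply Lemma~\ref{cell} with length scale $r$ at the energy $\hbar^2r^{-2}$. It shows that $B(x,r/2)$ contributes $\cO(1)$ to the trace, and the same is true of the phase-space integral. The balls which meet $F_\hbar$ therefore contribute $\cO(L^{-3}\hbar^{-2})$ in total. We apply \eqref{lowsum} to the other balls and let $L\to\infty$.

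Expanding the phase-space integral for $V_\hbar$ to first order, we obtain for all $d\geq3$
\begin{multline}\label{low}
\limsup_{\hbar\to0}\Big|\hbar^{d-1}\Tr[\chi_{\rm low}g_0(H_{\tau,t})]-\frac1{(2\pi)^d\hbar}\int_{\R^{2d}}\chi_{\rm low}\,g_0(p^2+V)\,dxdp\\
-\frac1{(2\pi)^d}\int_\Sigma\chi_{\rm low}(\tau+t\beta)\,d\mu_\Sigma\Big|\leq C\varepsilon(\delta).
\end{multline}
This holds locally uniformly in $\tau$ and $t$, and here $C$ does not depend on $t$ or $\delta$.

\emph{The main region.} Let $\varphi\in C_0^\infty(0,\tau_1)$ be non-negative with integral one, where $\tau_1<\tau_0$. Put
\[
\omega_\hbar(t)=\int\varphi(\tau)\big(\hbar^{d-1}\Tr[g_0(H_{\tau,t})]-\hbar^{-1}W\big)d\tau,\qquad
\Theta_{\hbar,R}(t)=\frac1\pi\im\int\varphi(\tau)\mathcal D_R(\tau+i0,t)\,d\tau .
\]
The function $\omega_\hbar$ is non-decreasing, and $\hbar^{d-1}N(\hbar)-\hbar^{-1}W\leq\omega_\hbar(0)$ for small $\hbar$. By \eqref{bv} and Theorem~\ref{model}, $\Theta_{\hbar,R}$ is bounded by a polynomial in $t$, uniformly in $\hbar$ and $R$. By \eqref{stone}, Lemma~\ref{smooth} and \eqref{low}, $\omega_\hbar$ is locally bounded. Taking $\varphi$ supported in $(-\tau_1,0)$ reverses the comparison with $N(\hbar)$. We have used no property of $\beta_*$ so far, so the bound $\cO(\hbar^{1-d})$ is proved.

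Now suppose that $\oint\beta_*\,ds\geq1$ for almost every closed orbit. Fix $\tau$ with $\im\tau>0$ and $\hat\varphi_1\in C_0^\infty(-1,1)$, and put $n_\hbar(z)=\int\varphi_1(t)\cN(z)\,dt$. These holomorphic functions are uniformly bounded and vanish at $0$. By Proposition~\ref{gap}, the second derivative of $\kappa\mapsto n_\hbar(i\kappa\hbar)$ tends to zero boundedly. Every limit of these functions of $\kappa$ is thus affine and bounded on $[0,\infty)$. So $n_\hbar(iK\hbar)\to0$ for each $K$.

The second part of Theorem~\ref{model} now gives $n_\hbar(is/R)\to0$ for each $s>0$, when first $\hbar\to0$ and then $R\to\infty$. By Vitali's theorem, $n_\hbar(\cdot/R)$ tends to zero locally uniformly in the upper half-plane. Its boundary values then tend to zero weakly. Hence $\int\varphi_1(t)\mathcal D_R(\tau,t)\,dt\to0$. By \eqref{bv} and dominated convergence, every iterated weak limit $\Theta$ of $\Theta_{\hbar,R}$ satisfies $\hat\Theta=0$ on $(-1,1)$.

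Take any sequence $\hbar\to0$. By Helly's theorem, $\omega_\hbar$ converges pointwise along a subsequence to a non-decreasing function $\omega$. We combine \eqref{stone}, Lemma~\ref{smooth} and \eqref{low}, and let $R\to\infty$ along a subsequence. This gives, for almost every $t$,
\[
\omega(t)-S=\frac t{(2\pi)^d}\int_\Sigma\beta\,d\mu_\Sigma+\Theta(t)+r(t),\qquad\norm r_\infty\leq C(\varepsilon(\delta)+\tau_1).
\]
Lemma~\ref{beurling} and \eqref{betaprop} yield
\[
|\omega(0)-S|\leq\frac\pi{(2\pi)^d}\int_\Sigma\beta_*\,d\mu_\Sigma+C(\varepsilon(\delta)+\tau_1).
\]
We use this for both choices of the support of $\varphi$. Let $\tau_1\to0$, then let $\delta\to0$, and take the infimum over $\beta_*$. This proves \eqref{mainineq}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{best}]
For $\epsilon>0$ consider the weight
\[
\beta(x,p)=\frac1{|p|}\Big(\frac{|\pi_{p/|p|}\nabla V(x)|}{2\pi}+\epsilon\Big)\one_\Omega(x).
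\]
Along a closed orbit $p$ is Lipschitz. If $p$ vanishes somewhere, then $\oint\beta\,ds=\infty$. Otherwise $p/|p|$ is a closed curve on the sphere with speed $|\pi_{p/|p|}\nabla V|/|p|$. It lies in no open hemisphere, since $\oint p\,ds=0$. By Fenchel's argument \cite{Fen} its length is at least $2\pi$, so $\oint\beta\,ds\geq1$. Letting $\epsilon\to0$ we find
\[
\mathcal M\leq\frac1{4\pi}\int_{\mathbb S^{d-1}}|\pi_\omega e_1|\,d\omega\int_{\{V<0\}}|V|^{\frac{d-3}2}|\nabla V|\,dx .
\]
The integral over the sphere equals $|\mathbb S^{d-2}||\mathbb S^d|/|\mathbb S^{d-1}|$. This gives \eqref{bestineq}.

For $V=x^2-1$, almost every orbit is an ellipse with period $\pi$ and total curvature $2\pi$. By invariance of $\mu_\Sigma$, the right-hand side of \eqref{bestineq} equals $(2\pi)^{-d}\mu_\Sigma(\Sigma)$. The eigenvalues have spacing $2\hbar$, and those nearest to zero have multiplicity $(2+o(1))(2\pi)^{-d}\mu_\Sigma(\Sigma)\hbar^{1-d}$. The left-hand side of \eqref{bestineq} is at least half of the normalised jump of $N$. So equality holds throughout.
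\end{proof}

\begin{proof}[Proof of Theorem~\ref{two}]
Take $g=\infty$ on a Borel null set containing all points of $\Sigma$ on closed orbits, and $g=0$ elsewhere. Then every closed orbit is exceptional. Hence $\mathcal M=0$, which gives \eqref{twoterm}.

In the polyhedral case let $J$ be the union of the facets. Let $J'$ be a finite union of affine subspaces of codimension two, outside which $J$ is locally a hyperplane. The function $g=1/\dist(x,J')$ is integrable on $\Sigma$, and it has infinite integral along every orbit which meets $J'$.

Any other closed orbit meets $J$ at isolated times, so it is a polygon with vertices $x_j$. The tangential momentum is conserved at each vertex. This says that the vertices form a critical point of the convex function $\sum_j|p_j|\,|x_{j+1}-x_j|$ on the product of the corresponding hyperplanes, with the speeds $|p_j|$ held fixed. So they minimise this function. Two such minimisers have sides with the same directions, by the case of equality in the triangle inequality. There are only countably many sequences of hyperplanes and speeds, so only countably many directions occur. Setting $g=\infty$ on these directions makes every closed orbit exceptional, and again $\mathcal M=0$.
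\end{proof}

\end{document}
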